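# Kolyvagin's conjecture for Heegner cycles of unbounded weight and arbitrary slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge5$ split in an imaginary quadratic field. Under standard residual hypotheses, we show that the Kolyvagin system of Heegner cycles of a newform of any even weight is divisible by the product of its Tamagawa factors. Whether this bound is exact depends only on the residual representation. Hence Kolyvagin's conjecture, in refined form, spreads from the known cases to all congruent newforms of level prime to $p$ satisfying the Heegner hypothesis, whatever their weight, slope or ramification.

## 1. Introduction

### 1.1 The conjecture

Fix a prime $p\ge5$ and an imaginary quadratic field $K$ of discriminant $D_K<-4$ in which $p=v\bar v$ splits. Let $\mathcal O$ be the ring of integers of a finite extension $L/\mathbf Q_p$, with uniformiser $\varpi$ and residue field $\mathbf F$. Normalise $\operatorname{ord}\varpi=1$.

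Let $f=\sum a_m\mathsf q^m\in S_k(\Gamma_0(N))$ be a newform of weight $k=2r\geq 2$ with coefficients in $\mathcal O$. Let $V$ be its self-dual Galois representation. An arithmetic Frobenius $\mathrm{Fr}_\ell$ at $\ell\nmid Np$ has trace $b_\ell=a_\ell\ell^{1-r}$ and determinant $\ell$ on $V$. Let $T\subset V$ be the lattice of §2, and put $\bar T=T/\varpi$ and $W=V/T$. Call $f$ **admissible** if:

- **(H0)** $N\ge5$, $p\nmid N$, and every prime dividing $N$ splits in $K$.
- **(H1)** $\bar T|_{G_K}$ is absolutely irreducible, and some element of $G_K$ acts on it as $-1$.
- **(H2)** $H^0(\mathbf Q_p,\bar T)=0$.

Condition (H1) holds if the residual image contains $\mathrm{SL}_2(\mathbf F_p)$. Condition (H2) holds if $\bar T$ arises in some weight $4\le k_0<p$ and level prime to $p$.

A Kolyvagin prime is a prime $\ell\nmid Np$, inert in $K$, with $M(\ell)=\min(\operatorname{ord}(\ell+1),\operatorname{ord}a_\ell)>0$. For a square-free product $n$ of such primes and $1\le m\le M(n)=\min_{\ell\mid n}M(\ell)$, Heegner cycles give a derived class $c_{n,m}\in H^1(K,T/\varpi^m)$. Put
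$$\mathcal M_\infty(f)=\inf\{m-1:\ c_{n,m}\ne0\text{ for some }n\}.$$
Kolyvagin's conjecture ([Ko]; [Ma] in higher weight) says that $\mathcal M_\infty(f)<\infty$. Its *strong form* says that $\mathcal M_\infty(f)=0$.

For $q\ne p$ let $\Phi_q=W^{I_q}/(W^{I_q})_{\rm div}$. The total Tamagawa exponent away from $p$ is
$$t(f)=\sum_{q\mid N}\operatorname{length}\Phi_q^{\mathrm{Fr}_q=1}.$$
In (2.1) we define a local exponent $t_p(f)$ using the Bloch–Kato logarithm. It vanishes when $k<p$.

### 1.2 Previous results

In weight 2, W. Zhang [Zh] proved the strong form under ramification hypotheses, and Sweeting [Sw] proved non-vanishing under weaker ones. For elliptic curves, Jetchev [Je] bounded $\mathcal M_\infty$ below by each single Tamagawa exponent. Burungale–Castella–Grossi–Skinner [BCGS] proved Zhang's refined conjecture $\mathcal M_\infty=t$ for elliptic curves at split ordinary primes. See also [CS, LZ].

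In weight $k\ge4$, the conjecture has been proved in three ranges:

- $f$ ordinary and $k\equiv2\pmod{2(p-1)}$, by Longo–Vigni [LV];
- $f$ ordinary and $p>k+1$, by Longo–Pati–Vigni [LPV], building on Wang [Wa];
- $f$ non-ordinary and $p>k+1$, by Da Ronche [DR].

All three take $N$ square-free and impose ramification conditions on $\bar T$. I know of no general result for other weights, and of no higher weight formula for $\mathcal M_\infty$ with non-trivial Tamagawa factors.

### 1.3 New results

**Theorem A.** *Let $f$ be admissible, of any even weight, ordinary or not.*

1. *$\mathcal M_\infty(f)\ge t_p(f)+t(f)$.*
2. *If equality holds for one admissible newform $g$ with $\bar T_g\cong\bar T_f$, then it holds for $f$. The weights and levels of $f$ and $g$ may differ.*

Call an admissible newform $g$, of weight $k_0$ and level $N_0$, a **seed** if $k_0<p$ and $\mathcal M_\infty(g)\le t(g)$. By the cited theorems, an admissible $g$ is a seed in each case below. In (b)–(d) we assume that $N_0$ is square-free and that $\bar T_g$ is ramified at every prime dividing $N_0$; the cited conclusion is then $\mathcal M_\infty(g)=0$.

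- **(a)** $g$ comes from an elliptic curve that is ordinary at $p$, the residual image is $\mathrm{GL}_2(\mathbf F_p)$, and $D_K$ is odd ([BCGS, Theorem B], [CS, Theorem C]).
- **(b)** $k_0=2$, $g$ is ordinary, and the residual image is $\mathrm{GL}_2(\mathbf F_p)$ ([Zh, §9]).
- **(c)** $4\le k_0<p-1$, $g$ is ordinary with big image, $\#(\mathbf F_p^\times)^{k_0-1}>5$, and $p$ does not divide the index of the Hecke order of $g$ ([LPV, Theorem A], with the fuller list of hypotheses in [LPV2, Assumption 1.1]).
- **(d)** $k_0<p-1$, $g$ is non-ordinary, $\#(\mathbf F_p^\times)^{k_0-1}>5$, the Galois image contains $\mathrm{SL}_2(\mathbf Z_p)$, $\bar T_g$ is absolutely irreducible over the quadratic subfield of $\mathbf Q_p(\mu_p)$, and $a_q(g)=-q^{k_0/2-1}$ for some $q\mid N_0$ ([DR, §1.2]).

**Theorem B.** *Let $f$ be admissible with $\bar T_f\cong\bar T_g$ for some seed $g$. Then Kolyvagin's conjecture holds for $f$, and*
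$$\mathcal M_\infty(f)=t_p(f)+t(f).$$
*In particular, if $k<p$, the strong form holds if and only if $t(f)=0$.*

Thus $f$ need not satisfy $p>k+1$, be ordinary, have square-free level, or be residually ramified at the primes dividing $N$.

Write $\operatorname{ind}$ for the valuation of the largest scalar dividing an element of a free module. Let $y_K\in H^1_f(K,T)$ be the basic Heegner class.

**Corollary C.** *For $f$ as in Theorem B, suppose $\dim H^1_f(K,V)=1$. Then $y_K\ne0$, and*
$$\operatorname{length}\bigl(H^1_f(K,W)/\mathrm{div}\bigr)=2\bigl(\operatorname{ind}y_K-t_p(f)-t(f)\bigr).$$

**Example.** Take $p=5$, $K=\mathbf Q(\sqrt{-11})$, and the rank two curve $y^2+y=x^3+x^2-2x$ of conductor 389. It has $a_5=-3$ and gives a seed $g$ of type (a). Apply $\theta^a$, where $\theta=\mathsf q\,d/d\mathsf q$, multiply by the $(a+2b)$-th power of the Hasse invariant, and lift by the Deligne–Serre lemma. This gives a newform of level 389 and weight $2+10a+8b$ with the same $\bar T$. So Theorem B applies to forms of every even weight $k\ge26$. They are non-ordinary when $k\equiv4,6\pmod 8$.

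**Scope.** Theorem A uses no main conjecture and none of (a)–(d). Theorem B needs a seed, so it does not reach every residual representation. The paper [LPV] also allows inert $p$ and Shimura curves, which I do not treat.

Theorem A(1) also shows that [LPV, Assumption 2.4(3)] needs strengthening. That assumption requires ramification at a split prime $q\mid N$ only if $q\equiv1\pmod p$. But if $a_q=q^{r-1}$ and $\bar T$ is unramified at $q$, then $t(f)>0$ and the strong form fails. This is why (c) assumes ramification at every prime of the level.

### 1.4 Method

We deform $T$ by tamely ramified ring class characters and pass to a limit. This produces two power series: a determinant of Selmer groups, and a Kolyvagin derivative of CM values of a $p$-adic modular function. With Euler factors removed, both depend modulo $\varpi$ only on $\bar T$. A Kolyvagin system argument gives a divisibility between them, so equality passes from $g$ to $f$. The characters are trivial at $p$, so no Iwasawa theory at $p$ is needed. This is what frees the weight and the slope.

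The transfer follows Greenberg–Vatsal [GV]. Congruences of these CM values appear in [KL, LMX, Ng]. Ultraproducts of Selmer groups come from [Sw], the descent is modelled on [Mc, MR, Ho, Zh], and specialising near the trivial character comes from [BCGS]. The limit of tame characters is in the spirit of Taylor–Wiles patching. I understand that a similar device occurs in the recently announced $p$-converse theorem for elliptic curves (see [No]).

## 2. Heegner classes

Let $K[c]$ be the ring class field of conductor $c$, with group $\mathcal G_c$ over $K$, and let $\tau$ be complex conjugation. Fix a prime $\mathfrak q$ above each split prime $q$. These choices determine Heegner points $h_c\in X_0(N)(K[c])$ for $c$ prime to $NpD_K$.

Let $\mathcal W$ be the Kuga–Sato variety of dimension $k-1$ over $X_1(N)$. Realise $V$ as a quotient of $H^{k-1}(\mathcal W_{\bar{\mathbf Q}},L(r))$, and let $T$ be the image of the integral cohomology. The Heegner cycle is Scholl's projector applied to the $(r-1)$-th power of the graph of $c\sqrt{D_K}$, in the fibre over a lift of $h_c$. For $k=2$ it is the point minus a cusp.

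Multiply the cycles by a fixed non-zero integer $d$ so that they are $p$-integral and integrally homologically trivial. Take $d=1$ if $k<p$; this is the usual normalisation. Let $y_c$ be $c^{1-r}$ times the Abel–Jacobi image.

By (H1), $\bar T$ has no invariants over $K^{\rm ab}$. So $H^1(\,\cdot\,,T)$ is torsion-free over abelian extensions of $K$, and Galois-invariant classes descend uniquely. Since diamond operators act trivially on $V$, we get $y_c\in H^1(K[c],T)$. Put $y_K=\operatorname{cor}_{K[1]/K}y_1$.

We use the following standard facts ([Ne], [CH, §4]). Here $\ell\nmid cNpD_K$.

- **(E1)** $y_c$ lies in $H^1_f$ above $p$ and is unramified outside $Np$.
- **(E2)** $\operatorname{cor}y_{c\ell}=b_\ell y_c$ if $\ell$ is inert, and $\operatorname{cor}y_{c\ell}=(b_\ell-\mathrm{Fr}_{\mathfrak l}-\mathrm{Fr}_{\bar{\mathfrak l}})y_c$ if $\ell=\mathfrak l\bar{\mathfrak l}$ splits.
- **(E3)** If $\ell$ is inert, then $\operatorname{loc}y_{c\ell}=\mathrm{Fr}_\ell\operatorname{loc}y_c$ at every place above $\ell$.

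The factor $c^{1-r}$ makes the class of the cycle in its fibre a fixed multiple of $(\sqrt{D_K})^{r-1}$. This is preserved under conjugation by isogenies, including Frobenius. That is why (E2) and (E3) have exactly the same form as for Heegner points.

The series
$$\Theta_f=\sum_{p\nmid m}a_m m^{-r}\mathsf q^m$$
is an $\mathcal O$-integral $p$-adic modular form of weight 0, that is, a function on the ordinary locus. Let $\log_f$ be the Bloch–Kato logarithm paired with the differential $\omega_f$. Put $\mathcal E(Y)=1-a_pp^{-r}Y+p^{-1}Y^2$. The formula of Bertolini–Darmon–Prasanna gives:

- **(E4)** There is $C\in\mathbf Q_p^\times$, a unit if $k<p$, such that for all $c$ and all $\sigma\in\mathcal G_c$,
$$\mathcal E(\mathrm{Fr}_v)\log_f(\operatorname{loc}_v\sigma y_c)=C\,\Theta_f(\sigma h_c).$$

This is [BDP, 3.21–3.24] with $j=r-1$, which requires no bound on $k$. There it is stated for the generalised cycle of an isogeny $\phi$, with a factor $(\deg\phi)^{r-1}$. Contracting that cycle with $(\sqrt{D_K})^{r-1}$ gives $(\deg\phi)^{r-1}$ times a fixed multiple of our class (cf. [BDP2, §4.1]), so the factor cancels. The remaining constant involves only $d$, $2$, $\sqrt{D_K}$ and factorials of integers at most $k-2$.

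By (H2), $H^1(\mathbf Q_p,T)$ is free of rank two, and $H^1_f(\mathbf Q_p,T)$ is a rank one summand equal to its own annihilator. The Weil bounds give $\mathcal E(1)\neq0$. Define $t_p=t_p(f)\in\mathbf Z$ and a basis $\mathbf e$ of $H^1_f(\mathbf Q_p,T)$ by
$$\mathcal E(1)\log_f(\mathbf e)=C\varpi^{-t_p}.\tag{2.1}$$
Enlarging $\mathcal O$ multiplies $\mathcal M_\infty$, $t$ and $t_p$ by the same factor, so we may enlarge it freely.

**Lemma 1.** *If $k<p$, then $t_p=0$.*

*Proof.* Let $\mathsf M,\mathsf M'$ be the mutually dual Fontaine–Laffaille lattices of $T$ and $T^*(1)$. By the integral comparison theorem [FM], $\mathsf M$ is the image of the integral de Rham cohomology of $\mathcal W$. As $f$ has integral coefficients, $\omega_f=\varpi^a\omega$ with $a\ge0$ and $\omega$ a basis of $\mathrm{Fil}^0\mathsf M'$.

For $E/\mathbf Q_p$ unramified, [BK, Lemma 4.5] identifies $H^1_f(E,T)$ with $\mathsf M_E/(1-\varphi)\mathrm{Fil}^0\mathsf M_E$, and the logarithm with $(1-\varphi)^{-1}$. Since $\mathcal E(Y)=\det(1-Y\varphi)$, Cramer's rule gives
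$$\mathcal E(\mathrm{Fr}_v)\log_f(m)=\langle m,\omega_f\rangle-\mathrm{Fr}_v\langle m,\varphi\omega_f\rangle\qquad(m\in \mathsf M_E).$$
We have $\varphi\omega\in\mathsf M'$, so by (E4) $\varpi^a$ divides every $\Theta_f(h_c)$. The $h_c$ reduce to infinitely many points of the irreducible ordinary locus, and $\Theta_f\not\equiv0\pmod\varpi$. Hence $a=0$.

For $E=\mathbf Q_p$, the image of the displayed map is $\langle\mathsf M,(1-\varphi)\omega\rangle$. This is $\mathcal O$, because $\mathsf M'/(1-\varphi)\omega=H^1_f(\mathbf Q_p,T^*(1))$ is torsion-free by (H2). ∎

## 3. Auxiliary primes

Fix admissible $f,g$ with $\bar T_f\cong\bar T_g$, possibly equal. Let $\Sigma$ be the set of primes dividing either level, and $S$ the set of places of $K$ above $\Sigma\cup\{p\}$. For $i\ge1$ put
$$B_i=\{a\in K^\times/K^{\times p^i}: p^i\mid\operatorname{ord}_wa\ \text{ for all }w\notin S\},$$
$$\Omega_i=K\bigl(T_f/p^i,\ T_g/p^i,\ \mu_{p^i},\ B_i^{1/p^i}\bigr).$$
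The group $B_i$ is finite, and $\Omega_i/\mathbf Q$ is Galois. Let $\mathcal P_i$ be the set of unramified primes $\ell\notin\Sigma$ whose Frobenius in $\Omega_i$ is conjugate to $\tau$. For these, $p^i$ divides $\ell+1$, $a_\ell(f)$ and $a_\ell(g)$. For each inert $\ell$, fix a generator $\sigma_\ell$ of $\mathrm{Gal}(K[\ell]/K[1])$.

Let $z$ be the prime-to-$p$ part of an element of $G_K$ acting as $-1$ on $\bar T$. It acts as $-1$ on $T_f$ and $T_g$. It therefore fixes $\mu_{p^i}$, and hence $B_i^{1/p^i}$. So $z$ is central in $\mathrm{Gal}(\Omega_i/K)$, which gives
$$H^1(\Omega_i/K,\bar T)=0.\tag{3.1}$$

**Lemma 2.**

1. *For $\ell\in\mathcal P_i$ there is a homomorphism $\chi_\ell:\mathcal G_\ell\to\mathbf Z/p^i$ with $\chi_\ell(\sigma_\ell)=1$ and $\chi_\ell(\mathrm{Fr}_w)=0$ for all $w\in S$.*
2. *Let $(e_w)_{w\in S}$ be integers with $e_{\bar w}=-e_w$. There are a split prime $s\notin\Sigma\cup\{p\}$ and a surjection $\psi:\mathcal G_s\to\mathbf Z/p^i$, totally ramified above $s$, with $\psi(\mathrm{Fr}_w)=e_w$. Moreover both eigenvalues of $\mathrm{Fr}_s$ on $\bar T$ can be taken to be $-1$.*

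*Proof.* By class field theory, a continuous homomorphism
$$\prod_{w\in S}K_w^\times\times\prod_{w\notin S}\mathcal O_{K_w}^\times\to\mathbf Z/p^i$$
extends to the idele class group if it kills the image of $B_i$. The $(\tau=-1)$-part of an extension is trivial on rational ideles, so it is a ring class character.

For (1), use the $p^i$-th power residue symbol at $\ell\mathcal O_K$. It kills $B_i$ because this prime splits completely in $\Omega_i$. Also $\tau$ acts on it by $\ell\equiv-1$. Rescale so that $\sigma_\ell\mapsto1$.

For (2), put $\beta=\sum e_w\operatorname{ord}_w$. As $\mu_p\not\subset K$, the group $B_i$ injects into $K(\mu_{p^i})^\times/p^i$. So some $\xi\in\mathrm{Gal}(\Omega_i/K(\mu_{p^i}))$ of $p$-power order has Kummer character $-\beta$ on $B_i$. Choose a degree one prime $\mathfrak s$ with Frobenius $z\xi$. Then $\beta$ plus the residue symbol at $\mathfrak s$ kills $B_i$, and yields $\psi$. Finally, $\xi$ is unipotent on $\bar T$. ∎

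For such $s$, the element $b_s-2\equiv-4$ is a unit. Also, every finite module with composition factors $\bar T$ has zero local cohomology above $s$.

**Lemma 3.** *Let $\Bbbk/\mathbf F$ be finite and let $H\subset H^1(K,\bar T_\Bbbk)$ be finite-dimensional and $\tau$-stable. For $\ell\in\mathcal P_i$ at which $H$ is unramified, view $\operatorname{loc}_\ell$ in $\operatorname{Hom}_\tau(H,\bar T_\Bbbk)$ by evaluating at a Frobenius. Any non-zero polynomial of degree less than $p$ on this space is non-zero at $\operatorname{loc}_\ell$ for infinitely many $\ell\in\mathcal P_i$, for a suitable choice of Frobenius.*

*Proof.* The evaluations $\mathrm{ev}_\xi$, for $\xi\in G_{\Omega_i}$, form a $G_K$-stable subgroup of $\operatorname{Hom}(H,\bar T_\Bbbk)$. By (3.1) and absolute irreducibility, it spans this space over $\Bbbk$.

If $\mathrm{Fr}_\ell=\tau\xi$ on the field cut out by $H$ over $\Omega_i$, then $\operatorname{loc}_\ell=\mathrm{ev}_\xi+\tau\,\mathrm{ev}_\xi\tau$. By Chebotarev's theorem, the maps that occur infinitely often therefore include the $\mathbf F_p$-span of a $\Bbbk$-basis of $\operatorname{Hom}_\tau$. A non-zero polynomial of degree less than $p$ cannot vanish on such a set. ∎

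## 4. The derived classes

Put $D_\ell=\sum_{j=1}^\ell j\sigma_\ell^j$ and $D_n=\prod_{\ell\mid n}D_\ell$. By definition, $c_{n,m}$ restricts to $\sum_\rho\rho D_ny_n\bmod\varpi^m$, where $\rho$ runs over lifts of $\mathcal G_1$ to $\mathcal G_n$.

If $M(\ell)\ge m$, then $G_{K_\ell}$ acts trivially on $T/\varpi^m$, and
$$H^1(K_\ell,T/\varpi^m)=H_f\oplus H_{tr}.$$
Here $H_f$ is the unramified part, and the transverse part $H_{tr}$ is the kernel of restriction to $K[\ell]$. Each is free of rank two, is its own annihilator, and has $\tau$-eigenspaces of rank one (see [Ho, §1]).

**Lemma 4.** *If $M(n\ell)\geq m$, then $\operatorname{loc}_\ell c_{n\ell,m}$ is transverse, and it is the image of $\operatorname{loc}_\ell c_{n,m}$ under an isomorphism $H_f\to H_{tr}$.*

*Proof.* Take $c$ prime to $\ell$, and cocycles $y,y'$ representing $\rho y_c,\rho y_{c\ell}$ for some $\rho\in\mathcal G_{c\ell}$. Fix a place above $\ell$. Let $\sigma$ be an inertia element lifting $\sigma_\ell$, and let $\phi\in G_{K[c\ell]}$ be a Frobenius. Then $\phi$ acts on $T$ as $F^2$, where $F=\mathrm{Fr}_\ell$. The cocycle $y'$ vanishes on inertia.

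By (E2) and (E3) there are $a,a'\in T$ with
$$\sum_{j=0}^\ell\sigma^jy'=b_\ell y+\partial a,\qquad y'(\phi)=Fy(\phi)+(F^2-1)a'.$$
Evaluate the first equation at $\phi$ and use $(\ell+1)F-b_\ell=\ell F^{-1}(F^2-1)$. Since $F^2-1$ is injective on $T$, we obtain
$$a=\ell F^{-1}y(\phi)+(\ell+1)a'\equiv-Fy(\phi)\pmod{\varpi^m}.$$

Let $\eta$ be the cocycle on $G_{K[c]}$ that extends $D_\ell y'\bmod\varpi^m$. On $G_{K[c\ell]}$ we have $\partial(\eta(\sigma))=(\sigma-1)D_\ell y'=-\partial a$. There are no invariants, so
$$\eta(\sigma)=Fy(\phi),\qquad \eta(\phi)=\tfrac12\ell(\ell+1)y'(\phi)=0.$$
The prime $\ell\mathcal O_K$ splits completely in $K[c]$. Taking linear combinations over $\rho$ proves the lemma. ∎

Let $\mathcal F(n)$ be the Selmer structure that is transverse at $\ell\mid n$ and is the image of $H^1_f(K_w,T)$ elsewhere. For $w\nmid p$ we have $H^1(K_w,V)=0$, so $H^1_f(K_w,T)=H^1(K_w,T)$. This structure is self-dual. It is also *cartesian*: the conditions for different $m$ correspond under images by the projections and preimages by the inclusions.

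**Lemma 5.** *$c_{n,m}$ satisfies $\mathcal F(n)$.*

*Proof.* By (E1) and Lemma 4, only $w\in S$ remains. Apply Lemma 2(2) with $e_w=1$ and $p^i\ge[K[n]:K]$, and let $K'$ be the field cut out by $\psi$. Deriving $\operatorname{cor}_{K[ns]/K'K[n]}y_{ns}$ gives $c'\in H^1(K',T/\varpi^m)$. By (E2), $\operatorname{cor}_{K'/K}c'=(b_s-2)c_{n,m}$.

The place $w$ is inert in $K'$ and unramified in $K[n]$. So $K'K[n]/K'$ has local degree prime to $p$ at $w$. Over $K'K[n]$, the class $c'$ is locally the reduction of a class in $H^1_f(\,\cdot\,,T)$. Corestricting to $K_w$ shows the same for a unit multiple of $c_{n,m}$. ∎

Some authors define $\mathcal M_\infty$ by divisibility of $c_{n,M}$ in $H^1(K,T/\varpi^M)$, where $M=M(n)$. This gives the same number. Indeed, if $c_{n,m}=0$, then $c_{n,M}$ comes from a Selmer class modulo $\varpi^{M-m}$. That class lifts modulo $\varpi^M$ locally everywhere, hence globally, because (H1) kills the locally trivial classes in $H^1$ and so, by duality, in $H^2$.

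**Lemma 6.** *Suppose $m=\mathcal M_\infty(f)+1$ is finite. There is $\nu$ such that, for every large $i$, some product $n$ of $\nu$ distinct primes of $\mathcal P_i$ has $c_{n,m}\ne0$.*

*Proof.* By minimality of $m$, each $c_{n,m}$ comes from a unique class $\bar c_n\in H^1(K,\bar T)$, which satisfies $\mathcal F(n)$. Suppose $\bar c_n\ne0$ and $\ell_0\mid n$. It suffices to replace $\ell_0$ by a prime of $\mathcal P_i$.

Relax $\mathcal F(n)$ at $\ell_0$. By global duality, the image of the resulting Selmer group in $H^1(K_{\ell_0},\bar T)$ is its own annihilator. It is $\tau$-stable, so it meets both eigenspaces. Hence this Selmer group contains non-zero eigenclasses $d^+$ and $d^-$.

By Lemma 3, choose $\ell\in\mathcal P_i$, prime to $n$, at which $\bar c_n,d^+,d^-$ are all non-zero. Then $\operatorname{loc}_\ell\bar c_{n\ell}$ is a non-zero transverse class, and the $\operatorname{loc}_\ell d^\pm$ span $H_f$. So $\bar c_{n\ell}$ pairs non-trivially at $\ell$ with one of $d^\pm$. By reciprocity it does so at $\ell_0$ too. Lemma 4 now gives $\bar c_{n\ell/\ell_0}\ne0$. ∎

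## 5. Two power series

Let $\Lambda=\mathcal O[[\gamma-1]]$ and $R_i=\Lambda/(p^i,\gamma^{p^i}-1)$. Choose $s_i,\psi_i$ by Lemma 2(2), with $e_v=0$ and $e_{\mathfrak q}=1$ for $q\in\Sigma$. Let $\mathbf T_i=T\otimes R_i$, where $G_K$ acts on $R_i$ through $\gamma^{\psi_i}$. We use the same choices for $f$ and $g$.

### 5.1 Classes and CM sums

Let $n$ be a square-free product of primes of $\mathcal P_i$, and put $\chi_n=\prod_{\ell\mid n}\chi_\ell$, a product of $\mathbf Z/p^i$-valued functions. Consider
$$\sum_{\sigma\in\mathcal G_{ns_i}}\chi_n(\sigma)\,\sigma y_{ns_i}\otimes\gamma^{\psi_i(\sigma)}\in H^1(K[ns_i],\mathbf T_i).$$
By (E2), this sum vanishes if $\chi_n$ is replaced by $\chi_{n'}$ for a proper divisor $n'$ of $n$. Expanding $\chi_n(\rho\sigma)$ then shows that it is Galois-invariant. It descends to $\kappa_{n,i}\in H^1(K,\mathbf T_i)$.

The same vanishing lets us replace each factor $\chi_\ell$ by the operator $D_\ell$. This has two consequences.

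- **(K1)** At $\gamma=1$, the class $\kappa_{n,i}$ is the unit $b_{s_i}-2$ times the derived class of conductor $n$ modulo $p^i$.
- **(K2)** Lemma 4 holds for the $\kappa_{n,i}$, by its proof with $c=ns_i$.

Define
$$\delta_{n,i}=\sum_{\sigma\in\mathcal G_{ns_i}}\chi_n(\sigma)\,\Theta_f(\sigma h_{ns_i})\,\gamma^{\psi_i(\sigma)}.$$
Let $J\subset \mathcal G_{ns_i}$ be the common kernel of $\psi_i$ and the $\chi_\ell$. It contains $\mathrm{Fr}_v$ and $\mathrm{Fr}_{\bar v}$, so $p$ splits completely in its fixed field. Sum first over each coset of $J$. The partial sums of $\Theta_f$ lie in $\mathcal O$, so $\delta_{n,i}\in R_i$. The partial sums of Heegner classes localise into $H^1_f(\mathbf Q_p,T)$. By (E4) and (2.1):

- **(K3)** At $v$ and $\bar v$, the class $\kappa_{n,i}$ lies in $H^1_f(\mathbf Q_p,T)\otimes R_i$, and $\operatorname{loc}_v\kappa_{n,i}=\varpi^{t_p}\delta_{n,i}\,\mathbf e$.

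If $t_p<0$, read this with the power of $\varpi$ moved to the left.

### 5.2 Determinants

Let $\mathrm{Sel}^\Sigma_n(\mathbf T_i)$ consist of the classes that are zero at $v$, transverse at $n$, arbitrary at $\bar v$ and above $\Sigma$, and unramified elsewhere.

**Lemma 7.** *The Pontryagin dual of $\mathrm{Sel}^\Sigma_n(\mathbf T_i)$ has a square presentation over $R_i$. Its formation commutes with finite extension of $\mathcal O$ and with passage to Gorenstein quotients of $R_i$.*

*Proof.* Let $S'$ be $S$ together with the places above $ns_i$, and let $\nu$ be the number of primes dividing $n$. We have $H^0(K,\bar T)=0$ and $\mathrm{cd}_p\,G_{K,S'}\le2$. So the global Euler characteristic formula shows that $R\Gamma(G_{K,S'},\mathbf T_i)$ is represented by $R_i^a\to R_i^{a-2}$ in degrees 1 and 2.

By Poitou–Tate duality, $H^2$ surjects onto $\bigoplus_{\ell\mid n}H^2(K_\ell,\mathbf T_i)\cong R_i^{2\nu}$. Hence $H^1$ is the kernel of a map $R_i^a\to R_i^{a-2-2\nu}$. The Selmer group is the kernel of
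$$H^1\to H^1(K_v,\mathbf T_i)\oplus\bigoplus_{\ell\mid n}H^1(K_\ell,\mathbf T_i)/H_{tr}\cong R_i^{2+2\nu}.$$
This map extends to $R_i^a$ because $R_i$ is self-injective. So the Selmer group is the kernel of a square matrix, and its dual is the cokernel of the transpose.

If $R_i/I$ is Gorenstein, then $\mathbf T_i[I]\cong\mathbf T_i/I$. Moreover $\mathrm{Sel}^\Sigma_n(\mathbf T_i[I])=\mathrm{Sel}^\Sigma_n(\mathbf T_i)[I]$, by (H1) globally, by (H2) at $v$, and by triviality of the action at $\ell\mid n$. Dualising gives the last assertion. The same argument applies after extending $\mathcal O$. ∎

Let $\Delta_{n,i}\in R_i$ be the determinant of such a presentation. It generates the Fitting ideal.

### 5.3 Limits and congruences

Fix a non-principal ultrafilter on the positive integers; "almost all $i$" refers to it. An **index** is a sequence $\mathbf n=(n_i)$, given for almost all $i$, where $n_i$ is a product of a fixed number of distinct primes of $\mathcal P_i$. Since $\Lambda=\varprojlim R_i$ is compact, we have limits along the ultrafilter
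$$\delta_{\mathbf n}=\lim\delta_{n_i,i}\in\Lambda,\qquad\Delta_{\mathbf n}=\lim\Delta_{n_i,i}\in\Lambda.$$
Put $P_q(Y)=\det(1-\mathrm{Fr}_q^{-1}Y\mid V^{I_q})$ and
$$P=\prod_{q\in\Sigma}P_q,\qquad Q=P(\gamma)P(\gamma^{-1}),\qquad\mathcal L_{\mathbf n}=Q\,\delta_{\mathbf n}^2.$$
We have $Q\not\equiv0\pmod\varpi$ because $P(0)=1$. The Weil bounds give $P(1)\ne0$.

**Proposition 8.** *In $\Lambda/\varpi$, the elements $\Delta_{\mathbf n}(f)$ and $\Delta_{\mathbf n}(g)$ generate the same ideal. So do $\mathcal L_{\mathbf n}(f)$ and $\mathcal L_{\mathbf n}(g)$.*

*Proof.* The first claim is Lemma 7 for the quotient $R_i/\varpi$.

For the second, let $[q]$ be the operator $\mathsf q\mapsto\mathsf q^q$. The $P_q$ are the Euler polynomials of $\sum a_mm^{-r-s}$, so
$$\prod_{q\in\Sigma}P_q([q])\,\Theta_f=\sum_{(m,\,p\Sigma)=1}a_mm^{-r}\mathsf q^m.$$
Modulo $\varpi$, the right side depends only on $\bar T$. By the $\mathsf q$-expansion principle, these functions for $f$ and $g$ are congruent on the ordinary locus at a common level divisible only by primes of $\Sigma$.

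On Heegner points, $[q]$ is the quotient by the $\mathfrak q$-torsion, which acts as $\mathrm{Fr}_{\mathfrak q}$. Since $\chi_\ell(\mathrm{Fr}_{\mathfrak q})=0$ and $\psi_i(\mathrm{Fr}_{\mathfrak q})=1$, we get
$$P_f(\gamma^{-1})\,\delta_{\mathbf n}(f)\equiv P_g(\gamma^{-1})\,\delta_{\mathbf n}(g)\pmod\varpi.$$
Square this, and note that $P(\gamma)$ and $P(\gamma^{-1})$ generate the same ideal of the discrete valuation ring $\Lambda/\varpi$. ∎

## 6. The divisibility

### 6.1 Selmer modules at a point

Let $A$ be the ring of integers of a finite extension of $L$, with uniformiser $\pi$. Take $x\in\pi A$ and map $\Lambda\to A$ by $\gamma\mapsto1+x$. Assume $x$ is **regular**, meaning $Q(x)\ne0$. The point $x=0$ is regular, and there we take $A=\mathcal O$. Write $\operatorname{len}=\operatorname{ord}(\pi)\cdot\operatorname{length}_A$.

For $i$ large relative to $j$, the module $T_{i,j}=\mathbf T_i\otimes_\Lambda A/\pi^j$ is free over $A/\pi^j$. Its Cartier dual is its $\tau$-conjugate. So duality pairs its cohomology at $w$ with its cohomology at $\bar w$, as in [Ho, §1.3]. In this section duality has this meaning.

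At $w\in S$, the module $T_{i,j}$ is the reduction of a local representation $T_x$ independent of $i$: the unramified twist of $T\otimes A$ by $(1+x)^{e_w}$. Above $\Sigma$, regularity kills $H^0$ and $H^2$ of $T_x[1/p]$, and hence also $H^1$.

Define two Selmer structures on $T_{i,j}$. Both are the image of $H^1(K_w,T_x)$ above $\Sigma$, transverse at $n_i$, and unramified at the other places not above $p$. At $p$:

- $\mathcal F(\mathbf n)$ is the image of $H^1_f$ at both $v$ and $\bar v$.
- $\mathcal B(\mathbf n)$ is zero at $v$ and everything at $\bar v$.

Both are self-dual and cartesian. Let $\mathcal H$ be one of them, or a variant obtained by changing a condition at $v$, at $\bar v$ or at a sequence of primes $\ell_i\in\mathcal P_i$ to zero or to everything.

The Selmer groups of $T_{i,j}$ for $\mathcal H$ have order bounded independently of $i$, because the number of primes of $n_i$ is fixed and $s_i$ contributes nothing. So their ultraproduct $\mathrm{Sel}_{\mathcal H,j}$ is finite. By the cartesian property and (H1), $\mathrm{Sel}_{\mathcal H,j}=\mathrm{Sel}_{\mathcal H,j+1}[\pi^j]$. Put
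$$\mathcal S_{\mathcal H}=\varprojlim_j\mathrm{Sel}_{\mathcal H,j},\qquad\mathcal X_{\mathcal H}=\bigl(\varinjlim_j\mathrm{Sel}_{\mathcal H,j}\bigr)^\vee.$$
Then $\mathcal X_{\mathcal H}/\pi^j$ is dual to $\mathrm{Sel}_{\mathcal H,j}$, so $\mathcal X_{\mathcal H}$ is finitely generated. Also $\mathcal S_{\mathcal H}=\operatorname{Hom}(\mathcal X_{\mathcal H},A)$, and $\mathcal S_{\mathcal H}/\pi^j$ injects into $\mathrm{Sel}_{\mathcal H,j}$.

Ultraproducts are exact, and so are inverse limits of finite modules. For $\mathcal H\subset\mathcal H'$, Poitou–Tate duality [MR, Theorem 2.3.4] therefore gives an exact sequence
$$0\to\mathcal S_{\mathcal H}\to\mathcal S_{\mathcal H'}\to\bigoplus_w\mathcal H'_w/\mathcal H_w\to\mathcal X_{\mathcal H^*}\to\mathcal X_{\mathcal H'^*}\to0.\tag{6.1}$$
Here $*$ denotes the dual structure, and the local terms are the corresponding limits.

For fixed $j$ and large $i$, the image of $\kappa_{n_i,i}$ satisfies $\mathcal F(\mathbf n)$. Away from $\Sigma$ this follows from (E1), (K2) and (K3). Above $\Sigma$, the class lifts modulo $\pi^{j'}$, with $j'\to\infty$ as $i\to\infty$, and the images of $H^1(K_w,T_x/\pi^{j'})$ stabilise to the image of $H^1(K_w,T_x)$. We obtain
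$$\kappa_{\mathbf n}(x)\in\mathcal S_{\mathcal F(\mathbf n)},\qquad\operatorname{loc}_v\kappa_{\mathbf n}(x)=\varpi^{t_p}\delta_{\mathbf n}(x)\,\mathbf e.\tag{6.2}$$
By (K1) and Lemma 6,
$$\mathcal M_\infty(f)=\inf_{\mathbf n}\operatorname{ind}\kappa_{\mathbf n}(0).\tag{6.3}$$

### 6.2 Descent

Let $\boldsymbol\ell=(\ell_i)$ with $\ell_i\in\mathcal P_i$ prime to $n_i$. Join $\mathbf n$ and $\mathbf n\boldsymbol\ell$ by an **edge** if $\operatorname{loc}_{\boldsymbol\ell}\kappa_{\mathbf n}(x)\ne0$. By (K2), this is equivalent to $\operatorname{loc}_{\boldsymbol\ell}\kappa_{\mathbf n\boldsymbol\ell}(x)\ne0$. Put
$$\mathrm{sh}(\mathbf n)=\operatorname{len}(\mathcal X_{\mathcal F(\mathbf n)})_{\rm tors},\qquad \mathrm d(\mathbf n)=2\operatorname{ind}\kappa_{\mathbf n}(x)-\mathrm{sh}(\mathbf n).$$

**Proposition 9.** *Suppose $\kappa_{\mathbf n}(x)\ne0$.*

1. *$\mathcal S_{\mathcal F(\mathbf n)}$ has rank one, and $\mathrm d$ is constant along edges.*
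2. *If $\delta_{\mathbf n}(x)\ne0$, then $\mathcal X_{\mathcal B(\mathbf n)}$ is finite and*
$$\mathrm d(\mathbf n)=2t_p+2\operatorname{ord}\delta_{\mathbf n}(x)-\operatorname{len}\mathcal X_{\mathcal B(\mathbf n)}.$$
3. *There is a path from $\mathbf n$ to an index $\mathbf n'$ with*
$$\mathrm d(\mathbf n')=2\operatorname{ind}\kappa_{\mathbf n'}(x)=2t_p+2\operatorname{ord}\delta_{\mathbf n'}(x).$$

*Proof.* **Step 1: one edge.** Let $\mathbf n,\mathbf n\boldsymbol\ell$ be joined. Write "rel" and "str" for $\mathcal F(\mathbf n)$ with the full and the zero condition at $\boldsymbol\ell$.

The image $Y$ of $\mathcal S_{\rm rel}$ in $H_f\oplus H_{tr}\cong A^4$ is isotropic, so it has rank at most two. It contains a non-zero vector of each summand. Hence $Y$ has finite index in $Ae\oplus Ae'$, for primitive vectors $e\in H_f$ and $e'\in H_{tr}$. Therefore $\mathcal S_{\mathcal F(\mathbf n)}$ and $\mathcal S_{\mathcal F(\mathbf n\boldsymbol\ell)}$ both have rank $1+\operatorname{rank}\mathcal S_{\rm str}$.

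Suppose this rank is one. Then $\mathcal S_{\rm rel}\cong Y$ and $\mathcal X_{\rm str}$ is finite. Let $\alpha$ and $\beta$ be the colengths in $Ae$ of $Y\cap Ae$ and of the projection of $Y$, respectively. Define $\alpha',\beta'$ likewise for $e'$. Goursat's lemma gives $\alpha-\beta=\alpha'-\beta'$. By (K2),
$$\operatorname{ind}\kappa_{\mathbf n}(x)+\alpha=\operatorname{ind}\kappa_{\mathbf n\boldsymbol\ell}(x)+\alpha'.$$

By (6.1) there is an exact sequence
$$0\to H_{tr}/\mathrm{pr}(Y)\to\mathcal X_{\mathcal F(\mathbf n)}\to\mathcal X_{\rm str}\to0.$$
Its first term has torsion of length $\beta'$. The induced map on free quotients is the transpose of localisation, so its cokernel has length $\alpha$. Thus, and symmetrically,
$$\mathrm{sh}(\mathbf n)=\operatorname{len}\mathcal X_{\rm str}+\beta'-\alpha,\qquad\mathrm{sh}(\mathbf n\boldsymbol\ell)=\operatorname{len}\mathcal X_{\rm str}+\beta-\alpha'.$$
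The difference is $2(\alpha'-\alpha)$. Hence $\mathrm d(\mathbf n)=\mathrm d(\mathbf n\boldsymbol\ell)$.

**Step 2: shrinking a residual Selmer group.** Let $\mathcal H$ be $\mathcal F$ or $\mathcal B$. We claim that some path from $\mathbf n$ ends at an index whose residual $\mathcal H$-Selmer group has dimension at most one.

Put $U=\mathrm{Sel}_{\mathcal H(\mathbf n),1}$ and suppose $\dim U\ge2$. Let $\bar\kappa$ be the reduction of a primitive vector on the line of $\kappa_{\mathbf n}(x)$. For almost all $i$, these are represented in $H^1(K,\bar T\otimes A/\pi)$. We choose $\ell_i$ by Lemma 3, applied to the $\tau$-stable space they generate. We always require $\operatorname{loc}_{\boldsymbol\ell}\bar\kappa\ne0$, so that we get an edge. Put $U'=\mathrm{Sel}_{\mathcal H(\mathbf n\boldsymbol\ell),1}$. The localisations of $U$ and $U'$ at $\boldsymbol\ell$ are orthogonal and have the same kernel.

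Suppose first that $U$ lies in neither $\tau$-eigenspace. The linear forms of each sign then restrict to non-zero subspaces of $U^*$, which together span it. So some $\tau$-equivariant map to $\bar T\otimes A/\pi$ has rank two on $U$. Using a polynomial of degree three in Lemma 3, we can arrange $\operatorname{loc}U=H_f$. Then $\operatorname{loc}U'=0$ and $\dim U'=\dim U-2$.

Suppose next that $U$ lies in the $\epsilon$-eigenspace. Arrange $\operatorname{loc}U=H_f^\epsilon$. Then $\operatorname{loc}U'\subset H_{tr}^{-\epsilon}$. Either $\dim U'=\dim U-1$, or $U'$ has the same dimension and lies in neither eigenspace. In the latter case the previous paragraph applies. This proves the claim.

For $\mathcal H=\mathcal F$, the class at the end of the path is non-zero. So the residual dimension and the rank there are both one. With Step 1, this proves (1).

**Step 3: comparison at $p$.** Suppose $\delta_{\mathbf n}(x)\ne0$, and omit $\mathbf n$ from the notation. The map $\operatorname{loc}_v:\mathcal S_{\mathcal F}\to A\mathbf e$ is injective; let $a$ be the length of its cokernel. The structures $\mathcal F\cap\mathcal B$ and $\mathcal F+\mathcal B$ are dual.

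By (6.1) for $\mathcal F\cap\mathcal B\subset\mathcal F$, the module $\mathcal X_{\mathcal F+\mathcal B}$ has torsion of length $\mathrm{sh}+a$ and free quotient $\operatorname{Hom}(\mathcal S_{\mathcal F},A)$. By (6.1) for $\mathcal F\cap\mathcal B\subset\mathcal B$, the module $\mathcal X_{\mathcal B}$ is its quotient by the image of $H^1(K_{\bar v},T_x)/H^1_f\cong A$. This copy of $A$ maps to the free quotient by the transpose of $\operatorname{loc}_v$. Therefore
$$\operatorname{len}\mathcal X_{\mathcal B}=\mathrm{sh}+2a.\tag{6.4}$$
By (6.2), $\operatorname{ind}\kappa_{\mathbf n}(x)+a=t_p+\operatorname{ord}\delta_{\mathbf n}(x)$. This proves (2).

**Step 4: parity.** Modulo $\pi$, the duality pairing on a $\tau$-stable sum of local groups is $\langle\,\cdot\,,\tau\,\cdot\,\rangle$, where $\langle\,,\rangle$ is the Tate pairing. It is symmetric, because the pairing on $\bar T$ is alternating. For Lagrangian subspaces $Y,Z,Z'$ of a quadratic space in odd characteristic,
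$$\dim(Y\cap Z)-\dim(Y\cap Z')\equiv\dim Z/(Z\cap Z')\pmod2.$$

Take for $Y$ the image of the Selmer group relaxed at the places considered. Replacing $H_f$ by $H_{tr}$ then preserves the parity of the residual Selmer dimension, while replacing $\mathcal F$ by $\mathcal B$ changes it. By Step 2 the parity for $\mathcal F$ is odd, so for $\mathcal B$ it is even.

Step 2 for $\mathcal B$ thus ends at an index $\mathbf n'$ with $\mathcal X_{\mathcal B(\mathbf n')}=0$. The non-zero class $\kappa_{\mathbf n'}(x)$ cannot lie in $\mathcal S_{\mathcal B(\mathbf n')}=0$, so $\delta_{\mathbf n'}(x)\ne0$. Now (6.4) gives $\mathrm{sh}(\mathbf n')=a=0$, which proves (3). ∎

### 6.3 Tamagawa factors

For any $x$ define
$$\mathrm{tam}(x)=\sum_{q\in\Sigma}\sum_\pm\operatorname{len}\,(\Phi_q\otimes A)\big/\bigl((1+x)^{\pm1}\mathrm{Fr}_q-1\bigr).$$
The $\Lambda$-modules $(\Phi_q\otimes\Lambda)/(\gamma^{\pm1}\mathrm{Fr}_q-1)$ are finite. They are therefore killed by powers of $\varpi$ and of $\gamma-1$. Hence, for a constant $C_0$,
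$$\mathrm{tam}(x)\le C_0\min(1,\operatorname{ord}x),\qquad \mathrm{tam}(x)=2t(f)\ \text{ for }x\text{ close to }0.\tag{6.5}$$

**Lemma 10.** *If $x$ is regular and $\mathcal X_{\mathcal B(\mathbf n)}$ is finite, then*
$$\operatorname{ord}\Delta_{\mathbf n}(x)=\operatorname{len}\mathcal X_{\mathcal B(\mathbf n)}+\operatorname{ord}Q(x)+\mathrm{tam}(x).$$

*Proof.* Let $\mathrm{Sel}^\Sigma$ be the direct limit over $j$ of the ultraproducts of the groups $\mathrm{Sel}^\Sigma_{n_i}(T_{i,j})$. By Lemma 7, its dual has Fitting ideal $(\Delta_{\mathbf n}(x))$.

Put $W_x=T_x[1/p]/T_x$. Since $\mathcal S_{\mathcal B(\mathbf n)}=0$, Poitou–Tate duality gives
$$0\to\mathcal X_{\mathcal B(\mathbf n)}^\vee\to\mathrm{Sel}^\Sigma\to\bigoplus_{w\mid\Sigma}H^1(K_w,W_x)\to0.$$
By regularity, $H^1(K_w,W_x)$ is dual to $H^1(K_{\bar w},T_x)\cong H^0(K_{\bar w},W_x)$.

To compute these $H^0$, note that $(1+x)^{\pm1}\mathrm{Fr}_q-1$ is surjective on $(W^{I_q})_{\rm div}\otimes A$. Its kernel there has length $\operatorname{ord}P_q((1+x)^{\mp1})$. On the finite module $\Phi_q\otimes A$, its kernel and cokernel have equal length. Summing gives the formula. ∎

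**Proposition 11.** *If $\delta_{\mathbf n}\ne0$, then $\Delta_{\mathbf n}\neq0$ and $u_{\mathbf n}=\mathcal L_{\mathbf n}/\Delta_{\mathbf n}$ lies in $\Lambda$. If moreover $x$ is regular, $\delta_{\mathbf n}(x)\ne0$, and $\mathbf n'$ is as in Proposition 9(3), then*
$$\operatorname{ord}u_{\mathbf n}(x)=\operatorname{ord}u_{\mathbf n'}(x)=2\operatorname{ord}\delta_{\mathbf n'}(x)-\mathrm{tam}(x).\tag{6.6}$$

*Proof.* All but finitely many $x$ are regular with $\delta_{\mathbf n}(x)\ne0$. For these, Proposition 9(2) and Lemma 10 give $\Delta_{\mathbf n}(x)\ne0$ and
$$\operatorname{ord}u_{\mathbf n}(x)=\mathrm d(\mathbf n)-2t_p-\mathrm{tam}(x).\tag{6.7}$$
Now (6.6) follows from Proposition 9(1) and (3).

Since $\delta_{\mathbf n'}\in\Lambda$, we get $\operatorname{ord}u_{\mathbf n}(x)\ge-\mathrm{tam}(x)$. By Weierstrass preparation, $u_{\mathbf n}$ is a unit times $\varpi^bh_1/h_2$, with $h_1,h_2$ coprime distinguished polynomials. As $\mathrm{tam}$ is bounded, $h_2$ has no root, so $h_2=1$. Letting $\operatorname{ord}x\to0$ and using (6.5) gives $b\ge0$. ∎

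## 7. Proofs of the main results

### Proof of Theorem A(1)

We may assume $\mathcal M_\infty(f)<\infty$. By (6.3), choose $\mathbf n$ with $\operatorname{ind}\kappa_{\mathbf n}(0)=\mathcal M_\infty(f)$. Let $\mathbf n'$ be given by Proposition 9(3) at $x=0$. Then $\delta_{\mathbf n'}(0)\ne0$ and $\mathrm d(\mathbf n')=\mathrm d(\mathbf n)\le2\mathcal M_\infty(f)$. By Proposition 11 and (6.7),
$$0\le\operatorname{ord}u_{\mathbf n'}(0)\le2\bigl(\mathcal M_\infty(f)-t_p(f)-t(f)\bigr).\tag{7.1}$$
This proves the inequality. ∎

### Proof of Theorem A(2)

Suppose equality holds for $g$. By (7.1) for $g$, some $u_{\mathbf n}(g)$ is a unit of $\Lambda$.

*First we arrange that $\delta_{\mathbf n}(g)\not\equiv0\pmod\varpi$.* Working with $g$, choose a regular $x$ with $\delta_{\mathbf n}(x)\ne0$ and with $\operatorname{ord}x$ so small that $\mathrm{tam}(x)<2$. By (6.6), $u_{\mathbf n'}(g)$ is again a unit, and $\operatorname{ord}\delta_{\mathbf n'}(x)<1$. So $\varpi\nmid\delta_{\mathbf n'}(g)$. Replace $\mathbf n$ by $\mathbf n'$.

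*Next we pass to $f$.* By Proposition 8, in $\Lambda/\varpi$ we have
$$(\mathcal L_{\mathbf n}(f))=(\mathcal L_{\mathbf n}(g))=(\Delta_{\mathbf n}(g))=(\Delta_{\mathbf n}(f)),$$
and this ideal is non-zero. Hence $\delta_{\mathbf n}(f)\ne0$, and $u_{\mathbf n}(f)\in\Lambda$ by Proposition 11. Its reduction modulo $\varpi$ is a unit, so it is a unit.

*Finally we return to the trivial character.* Now work with $f$. Choose a regular $x\in\varpi\mathcal O$ with $\delta_{\mathbf n}(x)\ne0$, so close to $0$ that $\operatorname{ord}x>t(f)$ and $\mathrm{tam}(x)=2t(f)$. By (6.6) there is $\mathbf n'$ with $\operatorname{ord}\delta_{\mathbf n'}(x)=t(f)$. Since $\delta_{\mathbf n'}(0)\equiv\delta_{\mathbf n'}(x)\pmod x$, also $\operatorname{ord}\delta_{\mathbf n'}(0)=t(f)$. By (6.2) and (6.3),
$$\mathcal M_\infty(f)\le\operatorname{ind}\kappa_{\mathbf n'}(0)\le t_p(f)+t(f).$$
Part (1) gives equality. ∎

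### Proof of Theorem B

A seed $g$ has $t_p(g)=0$ by Lemma 1. So Theorem A(1) is an equality for $g$, and Theorem A(2) applies. The last assertion follows from Lemma 1 for $f$. ∎

### Proof of Corollary C

Take $x=0$. Then $\mathcal S_{\mathcal F(1)}=H^1_f(K,T)$, the module $\mathcal X_{\mathcal F(1)}$ is dual to $H^1_f(K,W)$, and $\kappa_1(0)$ is a unit times $y_K$. Consider the graph of indices with $\kappa_{\mathbf n}(0)\ne0$. It is non-empty by Theorem B and (6.3).

In any connected component, choose $\mathbf n$ with the fewest primes. Then $\kappa_{\mathbf n}(0)$ vanishes at each prime of $\mathbf n$, since otherwise an edge would lead to a smaller index. So it lies in $H^1_f(K,T)$.

Suppose $\mathbf n$ has a prime $\boldsymbol\ell_0$. As in Lemma 6, the Selmer module relaxed at $\boldsymbol\ell_0$ contains primitive $\tau$-eigenvectors $d^\pm$. By Lemma 3, choose $\boldsymbol\ell$ at which $d^+$, $d^-$ and $\kappa_{\mathbf n}(0)$ are non-zero. The reciprocity argument of Lemma 6 shows that $\mathbf n,\ \mathbf n\boldsymbol\ell,\ \mathbf n\boldsymbol\ell/\boldsymbol\ell_0$ is a path.

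The last index also has the fewest primes. Its class is therefore a non-zero element of $H^1_f(K,T)$ that vanishes at $\boldsymbol\ell$, whereas $\kappa_{\mathbf n}(0)$ does not vanish there. This contradicts rank one.

So every component contains $1$. Hence $y_K\ne0$, and $\mathrm d$ is constant on the graph. By (6.3) this constant is at most $2\mathcal M_\infty(f)$, and by Proposition 9(3) it is at least $2\mathcal M_\infty(f)$. Thus $2\operatorname{ind}y_K-\mathrm{sh}(1)=2\mathcal M_\infty(f)$, and Theorem B gives the formula. ∎

## References

- [BDP] M. Bertolini, H. Darmon, K. Prasanna, *Generalized Heegner cycles and p-adic Rankin L-series*, Duke Math. J. 162 (2013).
- [BDP2] M. Bertolini, H. Darmon, K. Prasanna, *p-adic L-functions and the coniveau filtration on Chow groups*, J. reine angew. Math. 731 (2017).
- [BK] S. Bloch, K. Kato, *L-functions and Tamagawa numbers of motives*, The Grothendieck Festschrift I (1990).
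- [BCGS] A. Burungale, F. Castella, G. Grossi, C. Skinner, *Non-vanishing of Kolyvagin systems and Iwasawa theory*, arXiv:2312.09301.
- [CH] F. Castella, M.-L. Hsieh, *Heegner cycles and p-adic L-functions*, Math. Ann. 370 (2018).
- [CS] F. Castella, T. Sano, *On refined nonvanishing conjectures by Kurihara and Kolyvagin*, arXiv:2601.14504.
- [DR] E. Da Ronche, *Kolyvagin's conjecture for modular forms at non-ordinary primes*, arXiv:2503.09955.
- [FM] J.-M. Fontaine, W. Messing, *p-adic periods and p-adic étale cohomology*, Contemp. Math. 67 (1987).
- [GV] R. Greenberg, V. Vatsal, *On the Iwasawa invariants of elliptic curves*, Invent. Math. 142 (2000).
- [Ho] B. Howard, *The Heegner point Kolyvagin system*, Compos. Math. 140 (2004).
- [Je] D. Jetchev, *Global divisibility of Heegner points and Tamagawa numbers*, Compos. Math. 144 (2008).
- [Ko] V. Kolyvagin, *On the structure of Selmer groups*, Math. Ann. 291 (1991).
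- [KL] D. Kriz, C. Li, *Goldfeld's conjecture and congruences between Heegner points*, Forum Math. Sigma 7 (2019).
- [LMX] A. Lei, K. Müller, J. Xia, *On the Iwasawa invariants of BDP Selmer groups and BDP p-adic L-functions*, arXiv:2302.06553.
- [LZ] Lei, Zhao, *Kolyvagin's conjecture at non-ordinary primes*, arXiv:2609.13088.
- [LPV] M. Longo, M. R. Pati, S. Vigni, *Kolyvagin's conjecture for modular forms*, arXiv:2412.02303.
- [LPV2] M. Longo, M. R. Pati, S. Vigni, *Anticyclotomic Iwasawa main conjectures for modular forms*, arXiv:2603.22483.
- [LV] M. Longo, S. Vigni, *The Tamagawa number conjecture and Kolyvagin's conjecture for motives of modular forms*, arXiv:2211.04907.
- [Ma] D. Masoero, *On the structure of Selmer and Shafarevich–Tate groups of even weight modular forms*, Trans. Amer. Math. Soc. 371 (2019).
- [MR] B. Mazur, K. Rubin, *Kolyvagin systems*, Mem. Amer. Math. Soc. 168 (2004).
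- [Mc] W. McCallum, *Kolyvagin's work on Shafarevich–Tate groups*, in *L-functions and Arithmetic* (1991).
- [Ne] J. Nekovář, *Kolyvagin's method for Chow groups of Kuga–Sato varieties*, Invent. Math. 107 (1992).
- [Ng] D.-N.-T. Nguyen, *Congruent modular forms and anticyclotomic Iwasawa theory*, arXiv:2503.00247.
- [No] *Notes on the p-converse to the Gross–Zagier and Kolyvagin theorem for odd p, as announced by OpenAI*, arXiv:2612.09147.
- [Sw] N. Sweeting, *Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory*, arXiv:2012.11771.
- [Wa] H. Wang, *Indivisibility of Heegner cycles over Shimura curves and Selmer groups*, J. Inst. Math. Jussieu 22 (2023).
- [Zh] W. Zhang, *Selmer groups and the indivisibility of Heegner points*, Camb. J. Math. 2 (2014).
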